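\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip,hyperref}

\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{alphacorollary}[alphatheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Ho}{H}
\newcommand{\Db}{\mathbf{D}^{\mathrm b}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\sHom}{\mathbf{R}\mathcal{H}om}
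\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\fS}{\mathfrak S}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\tang}{\mathrm T}

\title{A Narasimhan--Ramanan theorem for hereditary moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a smooth projective fine moduli space with exceptional structure sheaf, whose objects have no extensions of degree greater than one. We show that every symmetric power of the universal object defines a functor which is fully faithful on the orthogonal of its kernel. The images form self-dual semiorthogonal decompositions, and we compute their Hochschild (co)homology. We use this to embed the derived categories of a rational surface and of its Hilbert schemes of points into those of its moduli spaces of sheaves, with explicit bounds, and to compute the infinitesimal deformations of these moduli spaces. We also obtain both parts of Schofield's conjecture for quiver moduli of dimension at most three.
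\end{abstract}

\tableofcontents

\section{Introduction}

Narasimhan and Ramanan \cite{NR} proved that a coprime moduli space of bundles with fixed determinant on a curve has the same infinitesimal deformations as the curve. Results of this kind are now explained by the full faithfulness of the Fourier--Mukai functor given by the universal object.

Full faithfulness has been established one type of moduli space at a time. Krug--Sosna \cite{KS} prove it for $\Hilb^nS$, where $n\geq2$ and $S$ is a surface with $p_g=q=0$. Belmans--Fu--Raedschelders \cite{BFR} deduce that the first-order deformations of $\Hilb^nS$ are the noncommutative deformations of $S$, and note that the same would follow in higher rank from full faithfulness. For quiver moduli, the analogous results are obtained by Teleman quantization in \cite{BBFPR,BBFR}, under a numerical condition which Belmans--Petrella \cite{BP} identify with ample stability. On the other hand, full faithfulness fails for moduli spaces of height zero on $\PP^2$ \cite{Reede,BBFPR}.

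We show that these results for surfaces and quivers are instances of one theorem, whose proof uses neither a stability condition nor a construction of the moduli space. It says that the only obstruction to full faithfulness is the kernel of the functor.

Let $\cT$ be the derived category of a smooth projective variety, or of a finite-dimensional algebra of finite global dimension. Let $\cE$ be a family of objects $E_x\in\cT$ parametrized by a smooth projective variety $M$. We call it \emph{hereditary} if the $E_x$ are simple and pairwise Hom-orthogonal, the groups $\Ext^i(E_x,E_y)$ vanish for $i\neq0,1$, and the Kodaira--Spencer maps are bijective; see Definition~\ref{def:hereditary}. Write $\cT^{(k)}$ for the $k$th symmetric power of $\cT$. The family $\cE^{\boxtimes k}$ defines a functor $\Psi_k\colon\Db(M)\to\cT^{(k)}$ with a left adjoint
\[
  \Phi_k\colon\cT^{(k)}\to\Db(M).
\]
Up to dualization, $\Phi_1$ is the usual Fourier--Mukai functor. Let $\cC_k$ and $\cD_k$ be the essential images of $\Psi_k$ and $\Phi_k$, and set $\cD_k=0$ for $k<0$.

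\begin{alphatheorem}\label{thm:main}
Let $\cE$ be a hereditary family on a smooth projective variety $M$ of dimension $n\geq1$, with $\Ho^{\geq1}(M,\cO_M)=0$. There is a line bundle $L$ on $M$ such that the following hold for all $k\geq0$.
\begin{enumerate}
\item There is a semiorthogonal decomposition $\cT^{(k)}=\langle\cC_k,\ker\Phi_k\rangle$, and $\Phi_k$ restricts to an equivalence $\cC_k\cong\cD_k$. In particular, $\Phi_k$ is fully faithful if and only if its kernel is zero.
\item The subcategory $\cD_k$ is admissible, and there is a semiorthogonal decomposition
\[
  \Db(M)=\langle\cD_{n-1-k}^\vee\otimes L,\ \cD_k\rangle .
\]
\end{enumerate}
\end{alphatheorem}

The condition on $\cO_M$ is necessary, as it is equivalent to the case $k=0$ of the first statement. It holds automatically in our applications. The theorem therefore does not include the original setting of curves of genus at least two.

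The Hochschild--Kostant--Rosenberg decomposition of $M$ is cut off at degree $k$ by the category $\cD_k$.

\begin{alphatheorem}\label{thm:hochschild}
In the situation of Theorem~\ref{thm:main} we have
\[
  \HH^i(\cD_k)\cong\bigoplus_{p\leq k}\Ho^{i-p}(M,\textstyle\bigwedge^p\tang_M),
  \qquad
  \displaystyle\HH_i(\cD_k)\cong\bigoplus_{p\leq k}\Ho^{p-i}(M,\Omega^p_M).
\]
In particular, $\Ho^i(M,\tang_M)\cong\HH^{i+1}(\cC_1)$ for all $i\geq0$.
\end{alphatheorem}

We give three applications.

\paragraph{Moduli of sheaves on surfaces}
Let $S$ be a smooth projective surface with $p_g=q=0$ and polarization $H$. Let $M=\mathrm M_H(r,c_1,c_2)$ be the moduli space of Gieseker-semistable sheaves, where $c_1\in\Pic S$. We say that $M$ is \emph{fine} if all these sheaves are stable and a universal sheaf exists. We consider the condition
\begin{equation}\label{eq:ext2}
  \Ext^2(E,E')=0\quad\text{for all }[E],[E']\in M.
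\end{equation}
It holds on every such surface if $r=1$, and in every positive rank if $H\cdot K_S<0$.

\begin{alphatheorem}\label{thm:surfaces}
Let $M=\mathrm M_H(r,c_1,c_2)$ be fine, with $r\geq1$, and assume \eqref{eq:ext2}. Let $k\geq1$. Suppose that there is a slope-stable sheaf with invariants $(r,c_1,c_2-\ell)$, where either $\ell\geq2k^2$, or $\ell\geq k$ and $r\geq2k$. Then $\Phi_k$ gives a fully faithful functor
\[
  \Db(\Hilb^kS)\to\Db(M).
\]
\end{alphatheorem}

Thus in rank at least two the universal sheaf embeds $\Db(S)$ into $\Db(M)$ as soon as $c_2$ exceeds the smallest value attained by a slope-stable sheaf. In rank one we obtain an embedding of $\Db(\Hilb^kS)$ into $\Db(\Hilb^\ell S)$ for $\ell\geq2k^2$. For $k=1$ this is the theorem of Krug--Sosna, with the same bound.

\paragraph{Deformations and stabilization}
Combining Theorems~\ref{thm:hochschild} and~\ref{thm:surfaces} gives the following.

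\begin{alphacorollary}\label{cor:deformations}
Under the hypotheses of Theorem~\ref{thm:surfaces} we have $\Ho^i(M,\tang_M)\cong\HH^{i+1}(S)$ for $i\geq0$. In particular
\[
  \Ho^1(M,\tang_M)\cong\Ho^1(S,\tang_S)\oplus\Ho^0(S,\omega_S^\vee).
\]
Moreover, with $\mathrm e$ denoting the topological Euler characteristic,
\begin{align*}
  \mathrm b_{2k}(M)&=\mathrm e(\Hilb^kS)-\mathrm e(\Hilb^{k-1}S),\\
  \dim\Ho^i(M,\textstyle\bigwedge^k\tang_M)&=\dim\HH^{i+k}(\Hilb^kS)-\dim\HH^{i+k}(\Hilb^{k-1}S).
\end{align*}
\end{alphacorollary}

The stabilization of the Betti numbers for $c_2\gg0$ on rational surfaces with $H\cdot K_S<0$ is due to Coskun--Woolf \cite{CW}. For fine moduli spaces, Theorem~\ref{thm:surfaces} lifts it to derived categories.

On a del Pezzo surface we can decide full faithfulness in all cases, including minimal $c_2$ and rank zero. We write $\rho$ for the Picard number.

\begin{alphacorollary}\label{cor:del-pezzo}
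Let $S$ be a del Pezzo surface with any polarization. Let $M$ be a positive-dimensional fine moduli space of sheaves of dimension one or two on $S$. The Fourier--Mukai functor $\Db(S)\to\Db(M)$ is fully faithful if and only if $\rho(M)=\rho(S)+1$.
\end{alphacorollary}

The moduli spaces of height zero on $\PP^2$ have $\rho(M)=1$, which accounts for the negative results mentioned above.

\paragraph{Schofield's conjecture}
Schofield conjectured that the universal representation on a smooth projective quiver moduli space is a partial tilting bundle, and that it is a direct summand of a tilting bundle \cite[page~80]{Hille}. The first part is proved under ample stability in \cite{BBFPR,BP}. The second is proved for quiver flag varieties in \cite{Craw}.

\begin{alphacorollary}\label{cor:schofield}
Let $Q$ be an acyclic quiver and $\mathbf d$ a $\theta$-coprime dimension vector. Let $\cU$ be the universal representation on $M=\mathrm M^{\theta\text{-}\mathrm{st}}(Q,\mathbf d)$. Then $\Ext^{\geq1}(\cU,\cU)=0$ and $\Ho^{\geq1}(M,\tang_M)=0$. If $\dim M\leq3$, then $\cU$ is a direct summand of a tilting bundle.
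\end{alphacorollary}

We do not prove the second part of the conjecture in higher dimension.

\paragraph{The method}
The diagonal of $M$ is a degeneracy locus. This observation goes back to Ellingsrud--Str{\o}mme \cite{ES}; see also \cite{Beauville,KW}. Makarova--Meng \cite{MM} use a resolution of the diagonal of a quiver moduli space to construct an exceptional collection, and Krug \cite{Krug} embeds derived categories of moduli spaces into symmetric powers, which is the direction opposite to Theorem~\ref{thm:surfaces}.

We use the whole classical family of Eagon--Northcott complexes \cite[\S A2.6]{Eisenbud}. Each is spliced together from two halves, and the new point is that the halves are semiorthogonal. All these orthogonality relations are contained in the single equation $\Psi_{n-1}(L)=0$, which we deduce from $\Ho^{\geq1}(M,\cO_M)=0$ by adjunction.

\section{Hereditary families}\label{sec:families}

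We work over $\CC$. Varieties are connected, and pullbacks, pushforwards, tensor products and duals are derived. In a semiorthogonal decomposition $\langle\mathcal A,\mathcal B\rangle$ there are no morphisms from $\mathcal B$ to $\mathcal A$. Symmetric powers of complexes follow the Koszul sign rule, and $\Sym^k=0$ for $k<0$.

To treat varieties and algebras together, fix a smooth projective variety $S$ and a finite-dimensional algebra $\Lambda$ of finite global dimension. Let $\cT=\Db(S,\Lambda)$ be the bounded derived category of coherent $\cO_S\otimes\Lambda$-modules. Its symmetric powers are the equivariant derived categories
\[
  \cT^{(k)}=\Db_{\fS_k}(S^k,\Lambda^{\otimes k}),\qquad \cT^{(0)}=\Db(\CC).
\]
In each of them, $\bigoplus_i\Ext^i(F,F')$ is finite-dimensional for all objects $F,F'$.

Let $M$ be a smooth projective variety of dimension $n\geq1$. Let $\cE\in\Db(S\times M,\Lambda)$, with fibers $E_x\in\cT$.

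\begin{definition}\label{def:hereditary}
The family $\cE$ is \emph{hereditary} if for all closed points $x,y\in M$:
\begin{enumerate}
\item $\Ext^i(E_x,E_y)=0$ for $i\neq0,1$;
\item $\Hom(E_x,E_x)=\CC$, and $\Hom(E_x,E_y)=0$ for $x\neq y$;
\item the Kodaira--Spencer map $\tang_xM\to\Ext^1(E_x,E_x)$ is bijective.
\end{enumerate}
\end{definition}

\begin{example}\label{ex:hereditary}
The universal representation in Corollary~\ref{cor:schofield} is a hereditary family when $\dim M\geq1$. Here $S$ is a point and $\Lambda=\CC Q$.

The universal sheaf on a positive-dimensional fine moduli space of sheaves on a surface is hereditary if \eqref{eq:ext2} holds. Indeed, the moduli space is then smooth, and the last two conditions follow from stability and deformation theory. Connectedness is checked in Lemma~\ref{lem:regular}. By Serre duality, \eqref{eq:ext2} means that $\Hom(E',E\otimes\omega_S)=0$. In rank one this group embeds into $\Ho^0(S,\omega_S)$. It vanishes by comparing slopes if the rank is positive and $H\cdot K_S<0$, and also for one-dimensional sheaves if $-K_S$ is ample.
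\end{example}

\paragraph{The functors}
Let $\cE^{\boxtimes k}$ be the tensor product of the $k$ pullbacks of $\cE$ to $S^k\times M$, with its natural $\fS_k$-linearization. Write $p$ and $q$ for the projections to $S^k$ and $M$. We set
\[
  \Psi_k(G)=p_*(\cE^{\boxtimes k}\otimes q^*G),
  \qquad
  \Phi_k(F)=\bigl((q_*\sHom_{\Lambda^{\otimes k}}(p^*F,\cE^{\boxtimes k}))^{\fS_k}\bigr)^\vee .
\]
The projection formula gives the adjunction
\begin{equation}\label{eq:adjunction}
  \RHom(F,\Psi_kG)\cong\RG(M,\Phi_k(F)^\vee\otimes G)\cong\RHom(\Phi_kF,G).
\end{equation}
If $\Lambda=\CC$, then $\Phi_1(F)=(q_*(p^*F^\vee\otimes\cE))^\vee$. So $\Phi_1$ is fully faithful if and only if the Fourier--Mukai functor with kernel $\cE$ is.

Let $C$ be the relative Hom complex from the first to the second pullback of $\cE$ to $S\times M\times M$. It is a perfect complex on $M\times M$, with fiber $\RHom(E_x,E_y)$ at $(x,y)$. We write $C_x$ for its restriction to $\{x\}\times M$. By the K\"unneth formula,
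\begin{equation}\label{eq:points}
  \Psi_k(\cO_x)=E_x^{\boxtimes k},\qquad\Phi_k(E_x^{\boxtimes k})\cong\Sym^k(C_x)^\vee\cong\Sym^k(C_x^\vee).
\end{equation}

We will use the representability theorem of Bondal--Van den Bergh \cite{BVdB}: a cohomological functor $h$ from $\Db(M)$ to vector spaces, of either variance, is representable if $\bigoplus_ih(G[i])$ is finite-dimensional for all $G$. Recall also that the components of a semiorthogonal decomposition of $\Db(M)$ are admissible, and that an object which is left or right orthogonal to all shifts of skyscraper sheaves is zero.

\section{Eagon--Northcott complexes for hereditary families}\label{sec:EN}

Throughout this section $\cE$ is hereditary. For $k\geq0$ we write
\[
  k'=n-1-k.
\]

\subsection{Cutting the diagonal in two}

\begin{proposition}\label{prop:triangle}
For every $k\geq0$ there is an exact triangle on $M\times M$
\begin{equation}\label{eq:triangle}
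  \Sym^k(C^\vee)\to\cO_\Delta\to\Sym^{k'}(C)\otimes\det C\,[n].
\end{equation}
Its first term is a complex of vector bundles in degrees $[-k,0]$. Its third term is a complex of vector bundles in degrees at most $-k-1$.
\end{proposition}

\begin{proof}
The complex $C$ has Tor-amplitude $[0,1]$ and rank $1-n$. Since $M\times M$ is projective, we can represent it by a map of vector bundles $d\colon V^0\to V^1$, of ranks $e$ and $e+n-1$. Let $\pi\colon P\to M\times M$ be the bundle of lines in $V^0$. Let $Z\subset P$ be the zero scheme of the composition $\cO_P(-1)\to\pi^*V^0\to\pi^*V^1$.

We claim that $\pi$ maps $Z$ isomorphically onto $\Delta$. The identity of $\cE$ gives a nowhere vanishing section of $V^0|_\Delta$ which is killed by $d$. It defines a section $M\cong\Delta\to Z$ of the first projection $Z\to M$, along which $\cO_P(1)$ is trivial. By condition (2), the fiber of $Z\to M$ over $x$ has a single closed point. A tangent vector to this fiber consists of $\xi\in\tang_xM$ together with an extension of $\mathrm{id}_{E_x}$, up to scalars, to a map from the trivial first-order deformation of $E_x$ to its deformation along $\xi$. The obstruction to such an extension is the Kodaira--Spencer class of $\xi$. Hence $\xi=0$ by (3), and the tangent vector is zero by (2). So the fibers of the proper morphism $Z\to M$ are reduced points. It is therefore a closed immersion, and as it has a section it is an isomorphism.

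Thus $Z$ has codimension $(2n+e-1)-n=\operatorname{rk}V^1$ in $P$. Consequently $\cO_Z(k)\cong\cO_Z$ is resolved by the Koszul complex with terms
\[
  \textstyle\bigwedge^j\pi^*(V^1)^\vee\otimes\cO_P(k-j)\quad\text{in degree }-j,\qquad0\leq j\leq e+n-1.
\]
We push forward the subcomplex formed by the terms with $j\leq k$, and the corresponding quotient complex.

The terms of the subcomplex have no higher direct images. Their direct images $\bigwedge^j(V^1)^\vee\otimes\Sym^{k-j}(V^0)^\vee$ form the complex $\Sym^k(C^\vee)$.

The terms of the quotient have direct images only in degree $e-1$, and only when $j\geq k+e$. Put $i=e+n-1-j$, so that $0\leq i\leq k'$. The direct image is then
\[
  \textstyle\bigwedge^iV^1\otimes\Sym^{k'-i}V^0\otimes\det V^0\otimes(\det V^1)^\vee,
\]
and it sits in total degree $i-n$. By relative duality and the self-duality of the Koszul complex, the differentials are dual to those of $\Sym^{k'}(C^\vee)$. So the quotient pushes forward to $\Sym^{k'}(C)\otimes\det C\,[n]$.
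\end{proof}

The next lemma is the argument of \cite{ES,Beauville,KW}. It verifies the hypothesis on $\cO_M$ in our applications.

\begin{lemma}\label{lem:regular}
Let $M$ be one of the moduli spaces of Example~\ref{ex:hereditary}, where the surface has $p_g=q=0$. Then $M$ is connected, and $\Ho^*(M,\mathbb Q)$ is spanned by algebraic classes. In particular $\Ho^{\geq1}(M,\cO_M)=0$.
\end{lemma}

\begin{proof}
The scheme $M$ is smooth of pure dimension $n=1-\chi(E_x,E_x)$, and the description of $Z$ above did not use connectedness. The Porteous formula gives $[\Delta]=c_n(-[C])$.

We can write $\operatorname{ch}(C)=\sum_i\alpha_i\boxtimes\beta_i$, where the $\alpha_i$ and $\beta_i$ are algebraic classes with constant components in degree zero. For a quiver this follows from the standard resolution of a representation. For a surface it follows from Grothendieck--Riemann--Roch, because $\Ho^*(S,\mathbb Q)$ is spanned by algebraic classes. Since $[\Delta]$ acts as the identity on cohomology, $\Ho^*(M,\mathbb Q)$ is spanned by polynomials in the homogeneous components of the $\beta_i$. This implies all the statements.
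\end{proof}

\subsection{The vanishing theorem}

From now on we assume that $\Ho^{\geq1}(M,\cO_M)=0$. Then $\Pic^0M=0$, so the line bundle
\[
  L=\det C_x
\]
does not depend on $x$. Restricting \eqref{eq:triangle} to $\{x\}\times M$ and using \eqref{eq:points}, we obtain exact triangles
\begin{equation}\label{eq:point-triangle}
  \Phi_k\Psi_k(\cO_x)\to\cO_x\to\Phi_{k'}(E_x^{\boxtimes k'})^\vee\otimes L[n],
\end{equation}
in which the third term is zero if $k'<0$.

\begin{theorem}\label{thm:vanishing}
We have $\Psi_{n-1}(L)=0$.
\end{theorem}

\begin{proof}
Put $W=\Psi_{n-1}(L)$. For $k=0$ the first map in \eqref{eq:point-triangle} is a map $\cO_M\to\cO_x$. It is surjective, because the third term lies in negative degrees. By the assumption on $\cO_M$ it induces an isomorphism on all cohomology groups. Hence the third term has no cohomology, and \eqref{eq:adjunction} gives
\[
  \RHom(\Psi_{n-1}\cO_x,W)\cong\RG\bigl(M,\Phi_{n-1}(E_x^{\boxtimes(n-1)})^\vee\otimes L\bigr)=0
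\]
for every $x\in M$.

The functor $G\mapsto\Hom(\Psi_{n-1}G,W)$ is represented by an object $R\in\Db(M)$. We have just shown that $\RHom(\cO_x,R)=0$ for all $x$, so $R=0$. Taking $G=L$ gives $\Hom(W,W)=0$.
\end{proof}

The input to this proof concerns only the $\fS_{n-1}$-invariant part of $C_x^{\otimes(n-1)}$. The conclusion is the vanishing of the whole complex underlying $W$, which we may now test against arbitrary objects.

\begin{corollary}\label{cor:orthogonal}
Let $0\leq k\leq n-1$. For all $F\in\cT^{(k)}$ and $F'\in\cT^{(k')}$ we have
\[
  \RHom\bigl(\Phi_k(F),\Phi_{k'}(F')^\vee\otimes L\bigr)=0.
\]
Equivalently, $\Psi_k$ vanishes on $\cD_{k'}^\vee\otimes L$.
\end{corollary}

\begin{proof}
By the K\"unneth and projection formulas,
\[
  \RG\bigl(M,\Phi_k(F)^\vee\otimes\Phi_{k'}(F')^\vee\otimes L\bigr)
  \cong\RHom\bigl(F\boxtimes F',\Psi_{n-1}(L)\bigr)^{\fS_k\times\fS_{k'}},
\]
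where the Hom complex on the right is computed in $\Db(S^{n-1},\Lambda^{\otimes(n-1)})$. It vanishes by Theorem~\ref{thm:vanishing}.
\end{proof}

\begin{example}
Regard $\PP^n$ as the moduli space for the Kronecker quiver with $n+1$ arrows and dimension vector $(1,1)$. Then $C_x=[\cO\oplus\cO(1)\to\cO(1)^{\oplus n+1}]$ and $L=\cO(-n)$. Theorem~\ref{thm:vanishing} says that $\cO(-n),\dots,\cO(-1)$ have no cohomology. For $k\leq n$ we have $\cD_k=\langle\cO(-k),\dots,\cO\rangle$, so Theorem~\ref{thm:main} cuts Beilinson's collection in two.
\end{example}

\section{Main theorems and applications}

\subsection{Semiorthogonal decompositions and Hochschild (co)homology}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\Phi=\Phi_k$ and $\Psi=\Psi_k$. Let $\eta$ and $\varepsilon$ be the unit and counit of the adjunction.

We first show that $\Psi\varepsilon$ is invertible on skyscraper sheaves. By conditions (1) and (2),
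\[
  \Hom(\Phi\Psi\cO_x,\cO_x)\cong\Ho^0\bigl(\Sym^k\RHom(E_x,E_x)\bigr)=\CC.
\]
The counit is a nonzero element of this space. So is the first map in \eqref{eq:point-triangle}, since its cone lies in negative degrees. The two maps are therefore proportional, and the cone of $\varepsilon_{\cO_x}$ lies in $\cD_{k'}^\vee\otimes L$. By Corollary~\ref{cor:orthogonal} it is killed by $\Psi$.

Next, fix $F\in\cT^{(k)}$. The map
\[
  \Hom(F,\Psi\Phi\Psi G)\to\Hom(F,\Psi G)
\]
induced by $\Psi\varepsilon_G$ is a natural transformation between representable functors of $G$. It comes from a morphism between the representing objects. The cone of that morphism has no maps to any $\cO_x[i]$, so it is zero. As $F$ was arbitrary, $\Psi\varepsilon$ is an isomorphism of functors.

The first statement is now formal. The triangle identities show that $\eta\Psi$ is inverse to $\Psi\varepsilon$, and that $\Psi\Phi\eta=\eta\Psi\Phi$, since both are inverse to $\Psi\varepsilon\Phi$. It follows that $\Phi\eta\circ\varepsilon\Phi$ and the identity of $\Phi\Psi\Phi$ have the same adjoint. So $\varepsilon\Phi$ and $\Phi\eta$ are mutually inverse as well. Hence $\cC_k$ consists exactly of the objects on which $\eta$ is invertible, and $\cD_k$ of those on which $\varepsilon$ is invertible. These are thick subcategories, and $\Phi$ and $\Psi$ restrict to inverse equivalences between them. The cone of any $\eta_F$ lies in $\ker\Phi$, and the cone of any $\varepsilon_G$ lies in $\ker\Psi$. With \eqref{eq:adjunction} this gives
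\[
  \cT^{(k)}=\langle\cC_k,\ker\Phi\rangle,\qquad\Db(M)=\langle\ker\Psi,\cD_k\rangle.
\]

In particular all $\cD_k$ are admissible. By Corollary~\ref{cor:orthogonal} the pair $(\cD_{k'}^\vee\otimes L,\cD_k)$ is semiorthogonal, so it generates an admissible subcategory. This subcategory contains every skyscraper sheaf by \eqref{eq:point-triangle}, so its orthogonal is zero.
\end{proof}

For Theorem~\ref{thm:hochschild} we use the following results from \cite[\S\S3, 4 and 7]{Kuznetsov}.

\begin{theorem}[Kuznetsov]\label{thm:kuznetsov}
Let $X$ be a smooth projective variety with $\Db(X)=\langle\mathcal A,\mathcal B\rangle$. Let $K\to\cO_\Delta\to K'$ be the triangle of kernels of the projections to $\mathcal B$ and $\mathcal A$. Then
\[
  \HH^i(\mathcal B)\cong\Ext^i(K,K)\cong\Ext^i(K,\cO_\Delta),
  \qquad
  \HH_i(\mathcal B)\cong\Ho^{-i}(X,\Delta^*K),
\]
and $\HH_i(X)\cong\HH_i(\mathcal A)\oplus\HH_i(\mathcal B)$.
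\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hochschild}]
Write \eqref{eq:triangle} as $K\to\cO_\Delta\to K'$, and let kernels act from the first factor to the second. The restriction of $K$ to each $\{x\}\times M$ lies in $\cD_k$, and that of $K'$ lies in $\cD_k^\perp$. By base change, for $G\in\cD_k$ and $G'\in\cD_k^\perp$ we get
\[
  \mathrm{pr}_{1*}(K^\vee\otimes\mathrm{pr}_2^*G')=0,
  \qquad
  \mathrm{pr}_{1*}(K'\otimes\mathrm{pr}_2^*G^\vee)=0.
\]
Thus the functor with kernel $K$ takes values in $\cD_k$, and the one with kernel $K'$ takes values in $\cD_k^\perp$. So \eqref{eq:triangle} is the triangle of projection kernels.

The fibers of $\Delta^*C$ have cohomology of constant dimensions $1$ and $n$. Locally on $M$ we therefore have $\Delta^*C\cong\cO\oplus\cO^{\oplus n}[-1]$. Hence $\mathcal H^{-p}(\Delta^*K)$ is locally free of rank $\binom np$ for $0\leq p\leq k$, and the other cohomology sheaves vanish. Since $\Delta^*K'$ lies in degrees at most $-k-1$, the map
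\[
  \mathcal H^{-p}(\Delta^*K)\to\mathcal H^{-p}(\Delta^*\cO_\Delta)=\Omega^p_M
\]
is surjective for $p\leq k$. Comparing ranks, it is an isomorphism. The Hochschild--Kostant--Rosenberg theorem now gives
\[
  \Delta^*K\cong\tau_{\geq-k}\Delta^*\cO_\Delta\cong\bigoplus_{p\leq k}\Omega^p_M[p].
\]
Both formulas follow from Theorem~\ref{thm:kuznetsov}, because $\Ext^i(K,\cO_\Delta)\cong\Ho^i(M,(\Delta^*K)^\vee)$.

The equivalence $\cC_k\cong\cD_k$ is given by a kernel, so it preserves Hochschild (co)homology. The last assertion is the case $k=1$, together with $\Ho^{\geq1}(M,\cO_M)=0$.
\end{proof}

\subsection{Moduli of sheaves on surfaces}

Let $S$ be a surface with $p_g=q=0$. By Bridgeland--King--Reid \cite{BKR} and Haiman \cite{Haiman}, there is a Fourier--Mukai equivalence $\Db(\Hilb^kS)\cong\cT^{(k)}$. Theorem~\ref{thm:main} reduces full faithfulness to exhibiting enough objects in the image of $\Psi_k$. We obtain them from products of lines of Hecke modifications.

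\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Fix $\mathbf s=(s_1,\dots,s_k)\in S^k$, and let $m_s$ be the number of indices $i$ with $s_i=s$. Let $E_0$ be a slope-stable sheaf with invariants $(r,c_1,c_2-\ell)$. Passing to its double dual can only increase $\ell$, so we may assume that $E_0$ is locally free.

There is a subsheaf $E'\subset E_0$ of colength $\ell-k$ such that
\[
  \dim\Hom(E',\cO_s)\geq2m_s\quad\text{for all }s.
\]
If $r\geq2k$, every subsheaf of this colength has this property. Otherwise $\ell\geq2k^2$. In that case, at each point with $m_s>0$ we replace $E_0\cong\cO^{\oplus r}$ by $\mathfrak m_s^{2m_s-1}\oplus\cO^{\oplus r-1}$. This module needs at least $2m_s$ generators, and it has colength $m_s(2m_s-1)$. These colengths add up to at most $2k^2-k\leq\ell-k$. We place the remaining colength at other points.

Choose two-dimensional subspaces $W_i\subset\Hom(E',\cO_{s_i})$ such that those belonging to the same point are linearly independent. Let $B\cong(\PP^1)^k$ parametrize a line in each $W_i$, and let $\cO_i(1)$ be the hyperplane bundle of the $i$th factor. By linear independence, the tautological map
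\begin{equation}\label{eq:hecke}
  E'\boxtimes\cO_B\to\bigoplus_{i=1}^k\cO_{s_i}\boxtimes\cO_i(1)
\end{equation}
is surjective. Its kernel $\mathcal G$ is a flat family of subsheaves of colength $\ell$ in $E_0$. These are slope-stable with invariants $(r,c_1,c_2)$. We obtain a morphism $f\colon B\to M$ and a line bundle $N$ on $B$ with $(\mathrm{id}\times f)^*\cE\cong\mathcal G\otimes N$. The sheaves in this family are singular at the arbitrarily chosen point $s_1$, so $\dim M\geq1$. By Example~\ref{ex:hereditary} and Lemma~\ref{lem:regular}, Theorem~\ref{thm:main} applies to $M$.

Put $G=f_*(N^{-k}\otimes\cO_B(-1,\dots,-1))$. By the projection formula, $\Psi_k(G)$ is the pushforward to $S^k$ of $\mathcal G^{\boxtimes k}\otimes\cO_B(-1,\dots,-1)$. Represent $\mathcal G$ by the complex \eqref{eq:hecke} in degrees $0$ and $1$. Then the term of degree $j$ in $\mathcal G^{\boxtimes k}$ is a sum of external products of a sheaf on $S^k$ with a line bundle $\cO_B(a_1,\dots,a_k)$, where $a_i\geq0$ and $\sum a_i=j\leq k$. After the twist, such a line bundle has no cohomology unless all $a_i$ are positive, which forces $a_1=\dots=a_k=1$. We conclude that
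\[
  \Psi_k(G)\cong\bigoplus_{\sigma\in\fS_k}\cO_{\sigma(\mathbf s)}[-k],
\]
with the equivariant structure induced from the trivial subgroup. This also holds when some of the $s_i$ coincide.

Now let $F\in\ker\Phi_k$. By \eqref{eq:adjunction} we have $\RHom(F,\Psi_kG)=0$. By Frobenius reciprocity the complex underlying $F$ then satisfies $\RHom_{S^k}(F,\cO_{\mathbf s})=0$. Since $\mathbf s$ was arbitrary, $F=0$. By Theorem~\ref{thm:main}, $\Phi_k$ is fully faithful.
\end{proof}

\subsection{Deformations and stabilization}

\begin{proof}[Proof of Corollary~\ref{cor:deformations}]
The hypotheses for $k$ imply those for every $j$ with $1\leq j\leq k$. So $\cD_j\cong\Db(\Hilb^jS)$ for $0\leq j\leq k$. The description of $\Ho^i(M,\tang_M)$ is Theorem~\ref{thm:hochschild} for $\cD_1$, combined with the Hochschild--Kostant--Rosenberg decomposition for $S$.

For the last two formulas, subtract the dimensions in Theorem~\ref{thm:hochschild} for $k-1$ from those for $k$. We also use that the cohomology of $M$ and of the Hilbert schemes is algebraic by Lemma~\ref{lem:regular}. This gives $\dim\Ho^k(M,\Omega^k_M)=\mathrm b_{2k}(M)$ and $\dim\HH_0(\Hilb^jS)=\mathrm e(\Hilb^jS)$.
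\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:del-pezzo}]
The universal sheaf is hereditary by Example~\ref{ex:hereditary}. Let $\mathcal K=\ker\Phi_1$, which is admissible by Theorem~\ref{thm:main}. We have $\dim\HH_0(S)=\rho(S)+2$. By Theorem~\ref{thm:hochschild} and Lemma~\ref{lem:regular} we have $\dim\HH_0(\cC_1)=\rho(M)+1$. Hence
\[
  \dim\HH_0(\mathcal K)=\rho(S)+1-\rho(M).
\]
The group $\mathrm K_0(S)$ is free, and the Chern character $\mathrm K_0(S)\otimes\CC\to\HH_0(S)$ is an isomorphism compatible with semiorthogonal decompositions. So $\mathrm K_0(\mathcal K)$ is free of rank $\rho(S)+1-\rho(M)$.

Pirozhkov \cite{Pirozhkov} proves that an admissible subcategory of the derived category of a del Pezzo surface is zero if its Grothendieck group is zero. Thus $\mathcal K=0$ if and only if $\rho(M)=\rho(S)+1$, and we conclude by Theorem~\ref{thm:main}.
\end{proof}

\subsection{Schofield's conjecture}

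To complete a partial tilting bundle we use the following special case of \cite[Theorem~3.1]{Bakhtary}. Here $\mathrm L_{\mathcal P}$ denotes left mutation through $\mathcal P$.

\begin{theorem}[Bakhtary]\label{thm:completion}
Let $X$ be a smooth projective variety with $\Db(X)=\langle\mathcal P,\mathcal Q\rangle$. Suppose that $\mathcal P$ and $\mathcal Q$ are generated by vector bundles $P$ and $F$ without higher self-extensions. If $\mathrm L_{\mathcal P}F$ has no cohomology sheaves in positive degrees, then $P$ is a direct summand of a tilting bundle on $X$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:schofield}]
We may assume that $n=\dim M\geq1$. Take $\Lambda=\CC Q$, so that $\Phi_1(\Lambda)=\cU^\vee$ generates $\cD_1$. Put $Y=\Psi_1\Phi_1(\Lambda)$. By Theorem~\ref{thm:main}, for $X\in\cC_1$ we have
\begin{equation}\label{eq:projective}
  \Hom(Y,X[i])\cong\Hom(\Lambda,X[i])=\Ho^i(X).
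\end{equation}
Since $\Lambda$ is hereditary, $Y\cong\bigoplus_i\Ho^i(Y)[-i]$. Each summand lies in the thick subcategory $\cC_1$. By \eqref{eq:projective}, the projection onto the $i$th summand is zero for $i\neq0$. So $Y$ is a module, and
\[
  \Ext^i(\cU^\vee,\cU^\vee)\cong\Ho^i(Y)=0\quad\text{for }i\neq0.
\]

The complex $\Delta^*C$ is
$\bigoplus_{i\in Q_0}\cU_i^\vee\otimes\cU_i\to\bigoplus_{a\colon i\to j}\cU_i^\vee\otimes\cU_j$
in degrees $0$ and $1$. It therefore has no hypercohomology in degrees at least two. By the proof of Theorem~\ref{thm:hochschild} it is isomorphic to $\cO_M\oplus\tang_M[-1]$. So $\Ho^{\geq1}(M,\tang_M)=0$.

For the last statement, note that $Y$ is a tilting object of $\cC_1$. By \eqref{eq:projective}, the $\End(Y)$-modules correspond to those objects of $\cC_1$ which are $\Lambda$-modules. There are no extensions of degree at least two between such objects, so $\End(\cU^\vee)\cong\End(Y)$ is hereditary. Dualizing the decomposition of Theorem~\ref{thm:main} for $k=1$ gives
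\[
  \Db(M)=\langle\mathcal P,\mathcal Q\rangle,\qquad\mathcal P=\langle\cU\rangle,\qquad\mathcal Q=\cD_{n-2}\otimes L^\vee.
\]
If $n=1$, then $\mathcal Q=0$ and $\cU$ is tilting. If $n=2$ put $F=L^\vee$, and if $n=3$ put $F=\cU^\vee\otimes L^\vee$. In both cases $F$ generates $\mathcal Q$, has no higher self-extensions, and has a hereditary endomorphism algebra.

Let $\mathrm S_{\mathcal Q}$ be the Serre functor of $\mathcal Q$. As $\End(F)$ is hereditary, $\mathrm S_{\mathcal Q}^{-1}F$ is represented by a complex of sums of summands of $F$ in degrees at most one. The standard relation between mutations and Serre functors reads
\[
  \mathrm L_{\mathcal P}F\cong\mathrm S_{\mathcal Q}^{-1}F\otimes\omega_M[n].
\]
This object lies in degrees at most $1-n$, so Theorem~\ref{thm:completion} applies.
\end{proof}

\end{document}
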